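\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[Unique continuation with optimal exponents]{Unique continuation with optimal exponents for discrete equations and averaged Carleman estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a solution to $|\Delta_d u|\le L|u|$ on $\Z^d$, $L\ge2$, has modulus at least $L^{-R}|u_0|$ on $R^{\lceil d/2\rceil-o(1)}$ sites of the cube of radius $R$. The exponent is optimal in every dimension. For $d\ge3$ it had been reached only at the level $e^{-CR^2}$. We prove the corresponding bound for Schr\"odinger evolutions at the optimal level $e^{-CR\log R}$, with no loss in the count when $d$ is even. We also show that the support has at least $cR^{\lceil d/2\rceil}$ points, as conjectured by Li.
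\end{abstract}

\maketitle

\section{Introduction}

This paper gives lower bounds for functions on the lattice that satisfy
\begin{equation}\label{schr}
|i\partial_tu_j+\Delta_du_j|\le L|u_j|,\qquad t\in[0,1],\ j\in\Z^d,
\end{equation}
or the stationary inequality
\begin{equation}\label{ell}
|\Delta_du_j|\le L|u_j|.
\end{equation}
Here $\Delta_du_j=\sum_{k=1}^d(u_{j+e_k}+u_{j-e_k}-2u_j)$, and we write $Q_R=\{j\in\Z^d:|j|_\infty\le R\}$. Solutions to discrete Schr\"odinger equations with bounded complex potentials are included. We ask on how many sites such a function must be not too small.

In the continuous case, Bourgain and Kenig \cite{BK} proved that a normalized bounded solution to $\Delta u+Vu=0$, with $V$ bounded, reaches the size $\exp(-CR^{4/3}\log R)$ in \emph{every} unit ball at distance $R$ from the origin. This was the key to Anderson localization for Bernoulli potentials in $\R^d$.

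In the discrete setting, Fern\'andez-Bertolin and Vega \cite{FV} used a Carleman inequality to show that a normalized solution to \eqref{schr} or \eqref{ell} has size at least $e^{-CR\log R}$ \emph{somewhere} near the sphere of radius $R$. Related results are in \cite{JLMP,FRS}. They also presented a version of an example of Jerison and Kenig which shows that the bound of \cite{BK} fails on the lattice. In fact solutions can be very sparse. The function
\begin{equation}\label{sparse}
u_j=\prod_{k=1}^{\lfloor d/2\rfloor}(-1)^{j_{2k}}\,\delta_{j_{2k-1},j_{2k}}
\end{equation}
is an eigenfunction of $\Delta_d$ and is nonzero on only about $R^{\lceil d/2\rceil}$ sites of $Q_R$; see \cite{Ji,Li1}. The substitute for the bound of Bourgain and Kenig is therefore an estimate
\begin{equation}\label{duc}
\#\{j\in Q_R:\ |u_j|\ge \exp(-CR^\alpha)|u_0|\}\ge cR^\beta,
\end{equation}
and the goal is to prove it with $\alpha=1$ and $\beta$ as close as possible to $\lceil d/2\rceil$.

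For $d\le2$ this is elementary. For $d=3$, Li and Zhang \cite{LZ}, building on \cite{BLMS,DS}, proved \eqref{duc} with $\alpha=1$ and some $\beta$ slightly above $3/2$. They also proved it with $\alpha=3$, $\beta=2$, up to a logarithm. In general dimension, Krymskii \cite{Kr} showed that the support has dimension at least $\log_2d-7$. Li \cite{Li1} conjectured that it has at least $cR^{\lceil d/2\rceil}$ points in $Q_R$, and proved a model of this statement on a simplex \cite{Li2}. Liu, Shi and Zhang \cite{LSZ} then obtained $cR^{\lceil d/2\rceil}/\log R$ sites with $\alpha=2$. Li, Liu and Zhang \cite[Section 1.3]{LLZ} point out the difficulty of bringing $\alpha$ close to $1$ by these techniques. They prove localization by means of a different estimate, which holds with high probability for random potentials.

We reach both exponents at once, for all bounded potentials and in all dimensions. We begin with evolutions, for which we are not aware of an earlier estimate of this kind.

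\begin{theorem}[Lower bound for Schr\"odinger evolutions]\label{thm1}
There are $C,c>0$, depending only on $d$, with the following property. Let $u_j\in C^1([0,1])$, $j\in\Z^d$, satisfy \eqref{schr} and
\[
\sup_j\int_0^1|u_j(t)|^2\,dt\le A^2,\qquad \int_{3/8}^{5/8}|u_0(t)|^2\,dt\ge1.
\]
Then, for $\gamma>0$ and $R\ge R_0(d,A,L,\gamma)$,
\[
\#\big\{j:\ R\le|j|_\infty\le2R,\ \|u_j\|_{L^2(0,1)}\ge e^{-CR\log R}\big\}\ge
\begin{cases}cR^{d/2},&d\text{ even},\\ R^{(d+1)/2-\gamma},&d\text{ odd}.\end{cases}
\]
\end{theorem}

The order $R\log R$ and the exponent $\lceil d/2\rceil$ are both optimal (Remark \ref{rem1}). In the stationary case the result is local, and no upper bound for the solution is needed.

\begin{theorem}[Lower bound for stationary solutions]\label{thm2}
Let $L\ge2$ and $R\ge1$, and let $u:Q_{R+1}\to\C$ satisfy \eqref{ell} for $j\in Q_R$. Then, for every $\gamma>0$,
\begin{equation}\label{main1}
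\#\{j\in Q_R:\ |u_j|\ge L^{-R}|u_0|\}\ge c_\gamma R^{\lceil d/2\rceil-\gamma},
\end{equation}
where $c_\gamma>0$ depends only on $d$ and $\gamma$. Moreover, with $C,c>0$ depending only on $d$,
\begin{equation}\label{main2}
\#\{j\in Q_R:\ |u_j|\ge (LR)^{-CR}|u_0|\}\ge cR^{d/2}.
\end{equation}
\end{theorem}

Thus \eqref{duc} holds with $\alpha=1$ and every $\beta<\lceil d/2\rceil$, while by \eqref{sparse} it fails for every $\beta>\lceil d/2\rceil$. Already for $d=3$ this raises the exponent of \cite{LZ} from about $3/2$ to $2-\gamma$. In every odd dimension, these exponents satisfy the condition $\alpha(\alpha-1)<\beta/d-1/2$ required by the multiscale analysis for Bernoulli potentials, as recalled in \cite{LSZ,LLZ}. We do not know whether the loss $R^{-\gamma}$ can be removed from \eqref{main1}, or from Theorem \ref{thm1} for odd $d$. For the support we can remove it, which proves \cite[Conjecture 1.2]{Li1}.

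\begin{theorem}[Size of the support]\label{thm3}
Let $R\ge1$, and let $u:Q_{R+1}\to\C$ satisfy $\Delta_du_j+V_ju_j=0$ on $Q_R$ for an arbitrary $V$. If $u_0\ne0$, then $\#\{j\in Q_R:u_j\ne0\}\ge cR^{\lceil d/2\rceil}$, where $c>0$ depends only on $d$.
\end{theorem}

As in \cite{FV}, we use weights whose logarithm has slope of order $\log R$, which makes the potential negligible, together with a positive commutator. The new point is that we use a whole family of weights. Each of them turns $|u|^2$ into a probability measure carried almost entirely by the sites where $u$ is large. We prove that no single site can receive much mass \emph{on average over the family}. The number of such sites is then bounded below, as in the Alexandrov--Bakelman--Pucci method. This gives the exponent $d/2$. In odd dimensions, the remaining half of a dimension comes from an alternative between an elliptic gain and propagation along bicharacteristics.

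The use of simplices, and the reduction to the operator $\partial_1+\dots+\partial_d$ by a factorial normalization, come from \cite{LZ,Li2,LSZ}. The propagation argument is modelled on the theorem of Bony and H\"ormander on normals to closed sets \cite[Section 8.5]{Ho}. Theorem \ref{thm3} is a short refinement of the algebraic method of \cite{Li2}.

In Section 2 we prove the averaged Carleman inequality. In Section 3 we use it to count sites and prove Theorem \ref{thm1}. Section 4 treats the stationary problem. Constants $c,C$ depend only on $d$, and further dependence is shown by a subscript.

\section{An averaged Carleman inequality}

To treat both problems at once, we let the solution take values in $\mathcal H=L^2(\nu)$, where $\nu$ is a $\sigma$-finite measure. Let $S$ be the operator of multiplication by a real measurable function $\omega$. Later $S$ will be either $0$ or $i\partial_t$ on the Fourier side.

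Let $R\ge1$. We call a family $(v_j)_{j\in Q_{R+1}}$ in the domain of $S$ \emph{$(R,T)$-admissible} if $v_0\ne0$ and
\begin{enumerate}
\item[(a)] for some $L\ge2$ with $T\ge R\log(LR)$, we have $\|(S+\Delta_d)v_j\|\le L\|v_j\|$ for $j\in Q_R$;
\item[(b)] either $S=0$, or $\|v_j\|\le e^T\|v_0\|$ for all $j\in Q_{R+1}$.
\end{enumerate}
In this section $v$ is $(R,T)$-admissible, $\|v_0\|=1$ and $R\ge8d$. Put
\[
n=\lfloor R/(8d)\rfloor,\qquad N=2dn,\qquad K=d+3,\qquad \eps=e^{-KT/n}.
\]
Then $R/8\le N\le R/4$, $\eps L\le R^{-K}$, $e\eps\le1$ and $\#Q_{R/2}\le e^{T/4}$.

The centers of the weights form the set $Y=\{y\in(\Z+\frac12)^d:|y|_\infty<n\}$, which has $(2n)^d$ points. For $y\in Y$ define the multi-index $a(j)=a(j,y)$ and the set $O_y$ by
\[
a_k(j)=|j_k-y_k|-\tfrac12,\qquad O_y=\{j\in\Z^d:|a(j)|_1\le N\}\subset Q_{R/2}.
\]
The signs of the coordinates of $j-y$ divide $\Z^d$ into $2^d$ orthants. On each of them $a$ is a bijection onto $\Z_{\ge0}^d$. For $\lambda\in\Lambda=[0,1]^d$ let
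\[
W_\lambda(a)=\frac{\eps^{|a|_1}e^{\lambda\cdot a}}{\sqrt{a!}},\qquad
Z(\lambda)=\sum_{j\in O_y}W_\lambda(a(j))^2\|v_j\|^2,\qquad
\mu_{y,\lambda}(j)=\frac{W_\lambda(a(j))^2\|v_j\|^2}{Z(\lambda)}.
\]
Thus $\mu_{y,\lambda}$ is a probability measure on $O_y$. Since $|a(0)|_1\le dn$, the term $j=0$ gives
\begin{equation}\label{Zlow}
Z(\lambda)^{1/2}\ge(\eps/R)^{dn}\ge e^{-(dK+1)T}.
\end{equation}
Let $C_0=dK+2$. The set whose size we want to bound is
\[
X=\{j\in Q_{R/2}:\ \|v_j\|\ge e^{-C_0T}\}.
\]
Since $W_\lambda\le1$, \eqref{Zlow} implies
\begin{equation}\label{mass}
\mu_{y,\lambda}(O_y\setminus X)\le e^{T/4-2T}\le 1/R.
\end{equation}

Finally, for $\sigma\in\{\pm1\}^d$ and $p\in[0,1]^d$ we set
\[
H_\sigma(\lambda,p)=\sum_{k=1}^d\sigma_ke^{-\lambda_k}\sqrt{p_k},\qquad h(\lambda,p)=\min_\sigma|H_\sigma(\lambda,p)|.
\]

\begin{lemma}[Averaged Carleman inequality]\label{carleman}
Let $y\in Y$, $j\in O_y$ and $b=a(j)$. Then
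\begin{equation}\label{av1}
\int_\Lambda\mu_{y,\lambda}(j)\,d\lambda\le C\prod_{k=1}^d(1+b_k)^{-1/2}.
\end{equation}
Moreover, for every $\eta>0$,
\begin{equation}\label{av2}
\int_{\{\lambda\in\Lambda:\,h(\lambda,b/N)\ge\eta\}}\mu_{y,\lambda}(j)\,d\lambda\le \frac{C_\eta}{\sqrt N}\prod_{k=1}^d(1+b_k)^{-1/2}.
\end{equation}
\end{lemma}

We first write the conjugated equation. We use the Fock space of $\mathcal H$-valued polynomials \cite{Ba}, in which
\[
F(w)=\sum_af_a\frac{w^a}{\sqrt{a!}},\qquad \|F\|^2=\sum_a\|f_a\|^2=\pi^{-d}\int_{\C^d}\|F(w)\|^2e^{-|w|^2}\,dw.
\]
We call $f_a$ the coefficients of $F$. The adjoint of $\partial_k$ is multiplication by $w_k$. For $\lambda\in\C^d$ let
\[
D_\lambda=\sum_{k=1}^de^{-\lambda_k}\partial_k+\eps S.
\]
Since $[\partial_k,w_l]=\delta_{kl}$ and $S$ is self-adjoint, every $F$ with coefficients in the domain of $S$ satisfies
\begin{equation}\label{comm}
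\|D_\lambda^*F\|^2=\|D_\lambda F\|^2+\sum_{k=1}^d|e^{-\lambda_k}|^2\,\|F\|^2.
\end{equation}
Fix $y$ and an orthant, and let $j(a)$ be the site of that orthant with multi-index $a$. Define $W_\lambda$ for complex $\lambda$ by the same formula, and let $F_\lambda$ have coefficients $W_\lambda(a)v_{j(a)}$ for $|a|_1\le N$, and $0$ otherwise.

\begin{lemma}\label{conj}
If $\Re\lambda\in\Lambda$, then $\|F_\lambda\|^2\le Z(\Re\lambda)$ and $\|D_\lambda F_\lambda\|^2\le CR^{-2K}Z(\Re\lambda)$.
\end{lemma}

\begin{proof}
The first bound is clear. For $|a|_1<N$ and $j=j(a)$, the coefficient of $D_\lambda F_\lambda$ of index $a$ is
\[
\eps W_\lambda(a)\Big(Sv_j+\sum_kv_{j(a+e_k)}\Big)=\eps W_\lambda(a)\Big((S+\Delta_d)v_j+2dv_j-\sum_{j'}v_{j'}\Big),
\]
where $j'$ runs over the other $d$ neighbors of $j$. Each $a(j')$ equals $a$ or some $a-e_k$. Hence $j'\in O_y$ and $|W_\lambda(a(j'))|\ge|W_\lambda(a)|$. These coefficients therefore contribute at most $C\eps LZ(\Re\lambda)^{1/2}$ to the norm.

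For $|a|_1=N$ the coefficient is $\eps W_\lambda(a)Sv_{j(a)}$. If $S\neq0$, conditions (a) and (b) give $\|Sv_{j(a)}\|\le CLe^T$, while $|W_\lambda(a)|\le(e\eps)^N\le e^{T-2dKT}$. So these coefficients contribute at most $C\eps Le^{3T-2dKT}$. By \eqref{Zlow} and $dK\ge4$, this is again at most $C\eps LZ(\Re\lambda)^{1/2}$.
\end{proof}

The second ingredient is an estimate on tori.

\begin{lemma}\label{torus}
Let $M$ be an invertible real $d\times d$ matrix, let $s_k>0$, and write $z=(s_ke^{i\theta_k})_{k=1}^d$. Then
\begin{equation}\label{tor1}
\int_{[0,2\pi]^d}\frac{d\theta}{(1+|Mz|)^{d+1}}\le\frac{C}{|\det M|\,s_1\cdots s_d}.
\end{equation}
Suppose also that, for some $r,\eta>0$, we have $s_k\le3r$ for all $k$ and $|\sum_k\sigma_ks_k|\ge\eta r$ for all $\sigma\in\{\pm1\}^d$. Then, for every $z_0\in\C$,
\begin{equation}\label{tor2}
\int_{[0,2\pi]^d}\frac{d\theta}{(1+|Mz|)^{d+1}(1+|\sum_kz_k-z_0|)^{3/2}}\le\frac{C_\eta}{r\,|\det M|\,s_1\cdots s_d}.
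\end{equation}
\end{lemma}

\begin{proof}
For each $\theta$, one of the angles $\alpha=\pi l/(d+1)$, $0\le l\le d$, satisfies $|\sin(\theta_k-\alpha)|\ge c$ for all $k$. Since $|Mz|$ does not change when $z$ is multiplied by $e^{-i\alpha}$, it suffices to treat the region where $\alpha=0$ works. We fix the signs of $\sin\theta_k$ and use the coordinates $x_k=s_k\cos\theta_k$. Then $d\theta\le C\,dx/(s_1\cdots s_d)$ and $|Mz|\ge|Mx|$. The function $\phi(x)=(1+|Mx|)^{-d-1}$ has integral $C/|\det M|$, and \eqref{tor1} follows.

For \eqref{tor2}, consider the meromorphic function
\[
\alpha\longmapsto\sum_ks_ke^{i\theta_k}\cot(\theta_k-\alpha).
\]
Its residue at $\theta_l$ is $-e^{i\theta_l}\sum\pm s_k$, where the sum runs over those $k$ with $\theta_k\equiv\theta_l$ modulo $\pi$. If all residues vanished, we would have $\sum_k\sigma_ks_k=0$ for some $\sigma$. Hence the function is not identically zero. This remains true if some $s_k$ vanish, and the pair $(s/r,\theta)$ then ranges over a compact set. So there are $\kappa\in(0,1)$ and a finite set of real angles, both depending only on $d$ and $\eta$, such that for each $\theta$ one of these angles satisfies
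\[
\min_k|\sin(\theta_k-\alpha)|\ge\kappa,\qquad\Big|\sum_ks_ke^{i\theta_k}\cot(\theta_k-\alpha)\Big|\ge\kappa r.
\]
After rotating $z$ and $z_0$, we may again take $\alpha=0$ and fix the signs of $\sin\theta_k$. Let $U$ be the corresponding region in the variable $x$, and put
\[
\Psi(x)=\sum_kz_k=\sum_k\Big(x_k\pm i\sqrt{s_k^2-x_k^2}\Big).
\]
Then $x\cdot\nabla\Psi=-i\sum_ks_ke^{i\theta_k}\cot\theta_k$ has modulus at least $\kappa r$ on $U$.

For $x\in U$ and $|\tau|$ small in terms of $\kappa$, the function $\tau\mapsto\Psi(e^\tau x)$ is defined and its second derivative is at most $C_\eta r$. So there is $\tau_0=\tau_0(d,\eta)\in(0,1]$ such that, for $|\tau|\le\tau_0$, its component in the direction of $x\cdot\nabla\Psi(x)$ increases with speed at least $\kappa r/2$. Let $\psi=(1+|\Psi-z_0|)^{-3/2}$ on $U$, and $\psi=0$ elsewhere. It follows that
\[
\int_0^{\tau_0}\psi(e^\tau x)\,d\tau\le C_\eta/r\qquad\text{for every }x\in\R^d.
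\]
Since $\phi(e^\tau x)\le\phi(x)$ for $\tau\ge0$, we get
\[
\tau_0\int\phi\psi\,dx=\int\!\!\int_0^{\tau_0}\phi(e^\tau x)\psi(e^\tau x)\,e^{\tau d}\,d\tau\,dx\le\frac{C_\eta}{r\,|\det M|}.
\]
This proves \eqref{tor2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{carleman}]
We may assume $v_j\ne0$. We work in the orthant of $j$ and write $\mu(\lambda)=\mu_{y,\lambda}(j)$. Let $\Lambda'\subset\Lambda$ be a closed cube.

\emph{Step 1. Reduction to one value of $\lambda$.}
The function $1/\mu$ is a positive combination of exponentials of linear functions, so $\log\mu$ is concave. Let $\mu^*$ be the maximum of $\mu$ on $\Lambda'$. The set $E=\{\lambda\in\Lambda':\mu(\lambda)\ge\mu^*/e\}$ is a convex body. For $t\ge1$, the set $\{\mu\ge e^{-t}\mu^*\}\cap\Lambda'$ is contained in the dilate of $E$ by $t$ about a maximum point. Hence $\int_{\Lambda'}\mu\le C\mu^*|E|$.

By John's theorem, $E$ contains an ellipsoid of volume at least $d^{-d}|E|$. Let $\lambda^0$ be its center, and let $M$ be the matrix whose rows are its semi-axes. Then $\lambda^0\pm q\in E$ for each row $q$, and
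\begin{equation}\label{john}
\int_{\Lambda'}\mu\,d\lambda\le C\,|\det M|\,\mu(\lambda^0).
\end{equation}

\emph{Step 2. Commutators.}
Fix a row $q$ of $M$. For complex $|\zeta|\le1$ put
\[
G_\zeta=\frac{e^{-\zeta q\cdot b}F_{\lambda^0+\zeta q}}{Z(\lambda^0)^{1/2}},\qquad D=D_{\lambda^0+\zeta q},\qquad B=-\partial_\zeta D=\sum_kq_ke^{-\lambda_k^0-\zeta q_k}\partial_k.
\]
With $t=\Re\zeta$ we have
\[
e^{-2tq\cdot b}\,\frac{Z(\lambda^0+tq)}{Z(\lambda^0)}=\frac{\mu(\lambda^0)}{\mu(\lambda^0+tq)}\le e.
\]
Lemma \ref{conj} therefore gives $\|G_\zeta\|\le C$ and $\|DG_\zeta\|\le CR^{-K}$.

The operator $B$ commutes with $D$, and it has norm at most $C\sqrt N$ on polynomials of degree at most $N$. The functions $G^m=B^mG_\zeta$ are holomorphic in $\zeta$, and since $K>d+1$,
\begin{equation}\label{DGm}
\|DG^m\|\le C\qquad(|\zeta|\le1,\ 0\le m\le2d+2).
\end{equation}
We claim that $\|G^m\|\le C$ for $|\zeta|\le2^{-m}$ and $m\le2d+2$. Assume this for some $m<2d+2$. By Cauchy's estimates, $\partial_\zeta G^m$ and $\partial_\zeta(DG^m)$ have norm at most $C$ for $|\zeta|\le2^{-m-1}$. Take the inner product of the identity
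\[
G^{m+1}=D\,\partial_\zeta G^m-\partial_\zeta(DG^m)
\]
with $G^{m+1}$. By \eqref{comm} and \eqref{DGm},
\[
\|G^{m+1}\|^2\le C\|D^*G^{m+1}\|+C\|G^{m+1}\|\le C+C\|G^{m+1}\|.
\]
The claim follows by induction.

Now take $\zeta=0$. The polynomial $G=G_0$ does not depend on $q$. With $z_k=e^{-\lambda^0_k}w_k$, the operators $B^*$ and $D^*$ are multiplication by $q\cdot z$ and by $\sum_kz_k+\eps\omega$. The commutator $[B,B^*]$ is a constant in $[0,d]$. So $B^m(B^*)^m$ is a linear combination, with bounded coefficients, of the operators $(B^*)^lB^l$, $l\le m$. The claim and \eqref{comm} then give
\[
\|(q\cdot z)^{2d+2}G\|\le C,\qquad\Big\|\Big(\sum_kz_k+\eps\omega\Big)G\Big\|\le C.
\]
By Young's inequality,
\[
\Omega:=(1+|Mz|)^{d+1}\Big(1+\Big|\sum_kz_k+\eps\omega\Big|\Big)^{3/2}\le(1+|Mz|)^{4d+4}+\Big(1+\Big|\sum_kz_k+\eps\omega\Big|\Big)^2.
\]
Using all the rows $q$, we conclude that
\begin{equation}\label{weighted}
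\int\!\!\int_{\C^d}|G|^2\,\Omega\,e^{-|w|^2}\,dw\,d\nu\le C.
\end{equation}

\emph{Step 3. The coefficient of index $b$.}
Let $f\in\mathcal H$ be this coefficient of $G$, so that $\|f\|^2=\mu(\lambda^0)$. On the torus $w_k=\rho_ke^{i\theta_k}$, Cauchy's formula and the Cauchy--Schwarz inequality give, $\nu$-almost everywhere,
\[
|f|^2\,\frac{\rho^{2b}}{b!}\le C\int|G|^2\,\Omega\,d\theta\int\Omega^{-1}\,d\theta.
\]
We integrate against $e^{-|\rho|^2}\prod_k2\rho_k\,d\rho_k$ over the box $\sqrt{b_k+1}\le\rho_k\le\sqrt{b_k+1}+1$. By Stirling's formula the integral of $\rho^{2b}/b!$ is at least $c$. Integrating also in $\nu$ and using \eqref{weighted}, we find
\begin{equation}\label{coef}
\mu(\lambda^0)\le C\sup\int\Omega^{-1}\,d\theta,
\end{equation}
where the supremum is over $\rho$ in the box and over the values of $\omega$.

Apply Lemma \ref{torus} with $s_k=e^{-\lambda_k^0}\rho_k\ge\sqrt{b_k+1}/e$. For $\Lambda'=\Lambda$, the bounds \eqref{john}, \eqref{coef} and \eqref{tor1} give \eqref{av1}.

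To prove \eqref{av2} we may assume that $N$ is large in terms of $\eta$, since otherwise \eqref{av1} suffices. The region of integration is covered by at most $C_\eta$ cubes $\Lambda'$ on which $h(\cdot,b/N)\ge\eta/2$. For such a cube, $s_k\le3\sqrt N$ and
\[
\Big|\sum_k\sigma_ks_k\Big|\ge\eta\sqrt N/2-2d\ge\eta\sqrt N/4\qquad\text{for all }\sigma.
\]
We can therefore use \eqref{tor2}, with $r=\sqrt N$, in place of \eqref{tor1}.
\end{proof}

\section{Lower bounds for solutions to discrete Schr\"odinger equations}

We keep the notation of Section 2. For fixed $j$, each multi-index $a(j,y)$ arises from at most $2^d$ centers $y$. Hence
\begin{equation}\label{sumy}
\sum_{y\in Y:\ j\in O_y}\ \prod_{k=1}^d(1+a_k(j,y))^{-1/2}\le CN^{d/2}.
\end{equation}

\begin{proposition}\label{half}
If $v$ is $(R,T)$-admissible and $R\geq1$, then
\[
\#\{j\in Q_R:\|v_j\|\ge e^{-C_0T}\|v_0\|\}\ge cR^{d/2}.
\]
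\end{proposition}

\begin{proof}
The set contains the origin, so we may assume $R\ge8d$. By \eqref{mass}, \eqref{av1} and \eqref{sumy},
\[
\tfrac12(2n)^d\le\sum_{y\in Y}\int_\Lambda\mu_{y,\lambda}(X)\,d\lambda\le CN^{d/2}\,\#X.\qedhere
\]
\end{proof}

In odd dimensions we need half a dimension more. Define
\[
\chi_\eta(y)=\int_\Lambda\mu_{y,\lambda}\big(\{j:h(\lambda,a(j)/N)\ge\eta\}\big)\,d\lambda.
\]
The same computation, with \eqref{av2} in place of \eqref{av1}, shows that for $R\ge\max(8d,2/\eta)$,
\begin{equation}\label{elliptic}
\chi_\eta(y)\ge\eta\ \text{ for at least half of the }y\in Y\quad\Longrightarrow\quad\#X\ge c_\eta R^{(d+1)/2}.
\end{equation}
When $\chi_\eta(y)$ is small, $(2N)^{-1}\log Z$ almost solves a Hamilton--Jacobi equation. The next lemma deals with the limiting case.

We use two standard facts about convex functions (see \cite{RW}). The gradient is continuous on the set where it exists. At almost every point, the function has a second order Taylor expansion and its gradient, as a map on that set, is differentiable (Alexandrov's theorem). For $I\subset\{1,\dots,d\}$, let $\R^I$ be the span of the $e_k$ with $k\in I$.

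\begin{lemma}\label{convex}
Let $g$ be convex on $(0,1)^d$, with $\nabla g\in[0,1]^d$ and $h(\lambda,\nabla g(\lambda))=0$ almost everywhere. Let $P$ be the closure of the set of its gradients. Then there are $I\subset\{1,\dots,d\}$ and $c_g>0$ such that, for all small $\delta$, the set $P\cap\R^I$ contains at least $c_g\delta^{-\lceil|I|/2\rceil}$ points at mutual $\ell^\infty$ distance at least $\delta$.
\end{lemma}

\begin{proof}
The functions $\partial_kg(\lambda)$ and $H_\sigma(\lambda,\nabla g(\lambda))$ are continuous on the set where $g$ is differentiable. At each point of that set, at least one of the $H_\sigma$ vanishes. Choose a point at which the number of vanishing functions in this finite list is smallest. By continuity and minimality, exactly the same functions vanish at all points of differentiability in a small open cube $U$ around it.

Let $I$ be the set of $k$ with $\partial_kg>0$ on $U$, and put $m=|I|$. If $m=0$, then $0\in P$ and we are done. Otherwise $g|_U$ depends only on the $m$ variables in $I$, and we discard the others. For one fixed $\sigma$ we then have
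\begin{equation}\label{HJ}
H(\lambda,\nabla g(\lambda))=0\quad\text{wherever $g$ is differentiable in }U,\qquad H(\lambda,p)=\sum_{k\in I}\sigma_ke^{-\lambda_k}\sqrt{p_k},
\end{equation}
and $H$ is smooth near the points $(\lambda,\nabla g(\lambda))$. Let $P'\subset P\cap\R^I$ be the closure of $\nabla g(U)$. Define maps $\Phi_t$ by
\[
\Phi_t(\lambda)_k=\partial_kg(\lambda)+t\sigma_ke^{-\lambda_k}\sqrt{\partial_kg(\lambda)}.
\]
We claim that if $g$ has a second order expansion at $\lambda^0\in U$, then $\Phi_t(\lambda^0)\in P'$ for all small $t$.

Choose a quadratic polynomial $\phi_0$ and a small closed ball $U'\subset U$ centered at $\lambda^0$, such that $g-\phi_0$ attains its maximum over $U'$ only at $\lambda^0$. For small $t\in\R$ and $\xi\in\R^m$, the method of characteristics gives a smooth solution $\phi(t,\lambda,\xi)$, defined near $U'$, of
\[
\partial_t\phi+H(\lambda,\nabla_\lambda\phi)=0,\qquad\phi(0,\lambda,\xi)=\phi_0(\lambda)+\xi\cdot\lambda.
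\]
Let $\Gamma(t,\xi)=\max_{U'}(g-\phi(t,\cdot,\xi))$. For small $(t,\xi)$ every maximum point is interior. At such a point the convex function $g$ is touched from above by a smooth function. Hence it is differentiable there, with $\nabla g=\nabla_\lambda\phi$, and \eqref{HJ} gives $\partial_t\phi=0$ at that point. The Lipschitz function $t\mapsto\Gamma(t,\xi)$ therefore has derivative zero almost everywhere, so $\Gamma(t,\xi)=\Gamma(0,\xi)$.

Since the maximum point for $(t,\xi)=(0,0)$ is unique, $\Gamma(0,\cdot)$ is differentiable at $\xi=0$, with gradient $-\lambda^0$. Let $\lambda^t$ be a maximum point for $(t,0)$. We have $\Gamma(0,\xi)\ge g(\lambda^t)-\phi(t,\lambda^t,\xi)$, with equality at $\xi=0$. Therefore
\[
\nabla_\xi\phi(t,\lambda^t,0)=\lambda^0.
\]
Differentiating the equation in $\xi$ shows that $\nabla_\xi\phi$ is constant along each characteristic, and equal to its starting point. So $(\lambda^t,\nabla g(\lambda^t))$ is the solution at time $t$ of $\dot\lambda=\nabla_pH$, $\dot p=-\nabla_\lambda H$, starting from $(\lambda^0,\nabla g(\lambda^0))$. Along this flow $\dot p_k=\sigma_ke^{-\lambda_k}\sqrt{p_k}$, and this quantity is conserved. Hence $\nabla g(\lambda^t)=\Phi_t(\lambda^0)$, which proves the claim.

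Taking $t=1/l$ with $l$ a large integer, we obtain a set of positive measure on which $\Phi_0$ and $\Phi_t$ are differentiable and take values in $P'$. If $\Phi_0'\xi=0$, then
\[
(\Phi_t'\xi)_k=-t\sigma_ke^{-\lambda_k}\sqrt{\partial_kg}\;\xi_k.
\]
So the kernels of $\Phi_0'$ and $\Phi_t'$ intersect trivially, and their ranks add up to at least $m$. One of the two maps thus has rank at least $r=\lceil m/2\rceil$ on a set of positive measure. On a smaller set of positive measure, this map is Lipschitz and a fixed $r\times r$ minor of its derivative is nonzero. Restrict it to a suitable $r$-dimensional coordinate slice, given by Fubini's theorem, and apply the area formula. We find that a coordinate projection of $P'$ onto $\R^r$ has positive Lebesgue measure. The lemma follows.
\end{proof}

\begin{lemma}\label{spread}
Let $\gamma,\delta_0\in(0,1)$. There is $\eta>0$, depending only on $d,\gamma,\delta_0$, with the following property. Suppose that $v$ is $(R,T)$-admissible, $R\ge8d/\eta$, $y\in Y$ and $\chi_\eta(y)<\eta$. Then there are a dyadic number $\delta\in[\eta,\delta_0]$, a set $I\subset\{1,\dots,d\}$, and at least $\delta^{\gamma-\lceil|I|/2\rceil}$ sites $j\in X$ at mutual $\ell^\infty$ distance greater than $2\delta R$, all satisfying
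\[
|j_k-y_k|\le\delta R\qquad\text{for }k\notin I.
\]
\end{lemma}

\begin{proof}
Suppose there is a counterexample for each $\eta=1/l$. All the data now depend on $l$, and $N\to\infty$. The functions
\[
g_l(\lambda)=\frac1{2N}\log\frac{Z(\lambda)}{Z(0)}
\]
are convex, and their gradients lie in $[0,1]^d$. After passing to a subsequence, they converge uniformly on $\Lambda$ to a convex function $g$.

Let $\lambda$ be an interior point at which $g$ is differentiable, and let $\kappa>0$. For small $t>0$, Chebyshev's inequality gives
\[
\mu_{y,\lambda}\big(\{\pm(a_k/N-\partial_kg(\lambda))\ge\kappa\}\big)\le\exp\Big(2N\big[g_l(\lambda\pm te_k)-g_l(\lambda)\mp t\,\partial_kg(\lambda)-t\kappa\big]\Big).
\]
If $t$ is fixed small enough, the bracket has a negative limit. Hence $a/N\to\nabla g(\lambda)$ in $\mu_{y,\lambda}$-probability. Since $\chi_{1/l}(y)\to0$, Fatou's lemma shows that $h(\lambda,\nabla g(\lambda))=0$ almost everywhere. Moreover, by \eqref{mass}, the distance from any point of $P$ to $\{a(j)/N:j\in X\cap O_y\}$ tends to zero.

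By Lemma \ref{convex}, we can fix $I$ and a dyadic $\delta\le\delta_0$ such that $P\cap\R^I$ contains at least $\delta^{\gamma-\lceil|I|/2\rceil}$ points at mutual distance at least $20\delta$. For large $l$, each of them is within $\delta$ of some $a(j)/N$ with $j\in X$. Two such sites satisfy
\[
|j-j'|_\infty\ge|a(j)-a(j')|_\infty\ge18\delta N>2\delta R.
\]
Also $|j_k-y_k|\le\delta N+\frac12\le\delta R$ for $k\notin I$. This is a contradiction when $l$ is large.
\end{proof}

\begin{proposition}\label{ceil}
Let $0<\gamma<1/4$. If $v$ is $(R,T)$-admissible and $R\ge1$, then
\[
\#\{j\in Q_R:\ \|v_j\|\ge\exp(-C_0R^\gamma T)\|v_0\|\}\ge c_\gamma R^{\lceil d/2\rceil-3\gamma}.
\]
\end{proposition}

\begin{proof}
We fix $\delta_0\le1/2$, small in terms of $d$ and $\gamma$ as specified below, and take $\eta$ from Lemma \ref{spread}. We argue by induction on $\lfloor R\rfloor$. For $R\le\max(8d/\eta,2^{1/\gamma})$ the origin alone gives the bound, if $c_\gamma$ is small. Let $R$ be larger, and normalize $\|v_0\|=1$. If the hypothesis of \eqref{elliptic} holds, we are done, again provided that $c_\gamma$ is small.

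Otherwise Lemma \ref{spread} assigns a pair $(\delta,I)$ to at least half of the centers $y$. In this paragraph, $c'$ denotes positive constants that depend on $d$ and $\gamma$ but not on $\delta_0$. The sum of $\delta^\gamma$ over all dyadic $\delta\le1$ is finite. So one pair $(\delta,I)$ is assigned to at least $c'\delta^\gamma n^d$ centers. Their projections onto the coordinates outside $I$ take at least $c'\delta^\gamma n^{d-|I|}$ values. Since $\delta R\ge1$, we can select at least $c'\delta^{\gamma-(d-|I|)}$ of these centers whose projections are at mutual distance greater than $4\delta R$. The sites given by Lemma \ref{spread} for all the selected centers are then at mutual distance greater than $2\delta R$. Because $d-|I|+\lceil|I|/2\rceil\ge\lceil d/2\rceil$, their number is at least
\[
c'\delta^{2\gamma-\lceil d/2\rceil}\ge\delta^{3\gamma-\lceil d/2\rceil},
\]
provided $\delta_0^\gamma\le c'$.

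For these sites $j\in X$, the cubes $j+Q_{\delta R}$ are disjoint and contained in $Q_R$. The translate $v_{j+\,\cdot}$ is $(\delta R,(C_0+1)T)$-admissible. By the induction hypothesis, each cube contains at least $c_\gamma(\delta R)^{\lceil d/2\rceil-3\gamma}$ sites at which the norm of $v$ is at least
\[
\exp\big(-C_0T-C_0(\delta R)^\gamma(C_0+1)T\big).
\]
If $(C_0+1)\delta_0^\gamma\le1/2$, this is at least $\exp(-C_0R^\gamma T)$, since $R^\gamma\ge2$. Adding over the cubes closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Throughout, $R$ is large in terms of $d,A,L,\gamma$.

We first cut off in time. Fix $\varphi_0\in C_c^\infty((0,1))$ with $0\le\varphi_0\le1$ and $\varphi_0=1$ on $[\frac38,\frac58]$. Put $m=\lceil R^2\rceil$ and $\varphi=\varphi_0^m$. Distinguishing the cases $\varphi_0\ge1/2$ and $\varphi_0<1/2$, we get $|\varphi'|\le Cm(\varphi+2^{-m})$. Let
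\[
\mathcal H=L^2(\R)\oplus\C,\qquad S=i\partial_t\oplus0,\qquad v_j=(\varphi u_j,\,2^{-m}A).
\]
After a Fourier transform in $t$, $S$ is multiplication by a real function. By \eqref{schr},
\begin{equation}\label{veq}
\|(S+\Delta_d)v_j\|\le(L+Cm)\|\varphi u_j\|_{L^2}+Cm2^{-m}A\le R^3\|v_j\|.
\end{equation}
Also $\|v_0\|\ge1$, and $\|v_j\|\le2A$ for all $j$.

Next we find one site in the ring, as in \cite[Theorem 1.1]{FV}. We include a short proof adapted to $v$. Let $r=\lfloor3R/2\rfloor$ and
\[
\beta_j=(2R^3)^{j_1}\sqrt{(j_1+r+1)!},\qquad j\in Q_{r+1}.
\]
Let $\tilde v=v$ on $Q_r$ and $\tilde v=0$ elsewhere, and put $f=\beta\tilde v$. Then
\[
\beta_j(S+\Delta_d)\tilde v_j=Sf_j+2R^3\sqrt{j_1+r+1}\,f_{j-e_1}+(\mathcal Ef)_j,\qquad\|\mathcal Ef\|_{\ell^2}\le4d\|f\|_{\ell^2}.
\]
The second term on the right is $2R^3$ times the operator of multiplication by $w$ in the Fock space with index $j_1+r+1$. By the computation that gave \eqref{comm}, the sum of the first two terms has norm at least $2R^3\|f\|_{\ell^2}$. On the left we use \eqref{veq}. The cutoff creates errors only at sites with $r\le|j|_\infty\le r+1$, so
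\[
(R^3-4d)\|f\|_{\ell^2}\le e^{CR\log R}\max_{r\le|j|_\infty\le r+1}\|v_j\|.
\]
Since $\|f\|_{\ell^2}\ge1$, there is $j^0$ with $r\le|j^0|_\infty\le r+1$ and $\|v_{j^0}\|\ge e^{-C_1R\log R}$, where $C_1=C_1(d)$.

Let $\tau=5(C_1+1)\log R$, and let $j^1$ maximize $\|v_j\|e^{-\tau|j-j^0|_\infty}$ over $\Z^d$. As $2A\le e^{R\log R}$, we have $|j^1-j^0|_\infty\le R/5$. Moreover,
\[
\|v_{j^1}\|\ge e^{-C_1R\log R},\qquad\|v_j\|\le e^{\tau|j-j^1|_\infty}\|v_{j^1}\|\quad\text{for all }j.
\]
Hence, for $1\le R'\le R/5$, the translate $v_{j^1+\,\cdot}$ is $(R',2\tau R')$-admissible, and $j^1+Q_{R'}$ lies in the ring $R\le|j|_\infty\le2R$.

For even $d$ we apply Proposition \ref{half} with $R'=R/5$. For odd $d$ we apply Proposition \ref{ceil}, with a parameter $\gamma'$ small compared with $\gamma/d$, and with $R'=R^{1-\gamma'}$. Note that $(R')^{1+\gamma'}\le R$. In both cases we obtain the required number of sites with $\|v_j\|\ge e^{-CR\log R}$, where $C=C(d)$. Finally $2^{-m}A\le\frac12e^{-CR\log R}$, so at these sites $\|u_j\|_{L^2(0,1)}\ge\frac12e^{-CR\log R}$.
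\end{proof}

\begin{remark}\label{rem1}
The function \eqref{sparse}, multiplied by $2$, satisfies the hypotheses of Theorem \ref{thm1} with $L=2d$. So the exponent $\lceil d/2\rceil$ cannot be increased. The free solution with initial datum $\delta_0$ has modulus $\prod_k|J_{j_k}(2t)|\le\prod_k1/|j_k|!$, where $J_m$ is the Bessel function. On the whole ring it is at most $e^{-(1-o(1))R\log R}$. So $CR\log R$ cannot be replaced by $o(R\log R)$.
\end{remark}

\section{Lower bounds for the stationary problem}

When $S=0$, admissibility requires no upper bound, and Theorem \ref{thm2} follows from the two propositions above.

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $u_0\ne0$. With $\mathcal H=\C$ and $S=0$, the function $u$ is $(R',R'\log(LR'))$-admissible for every $1\le R'\le R$. Proposition \ref{half} with $R'=R$ gives \eqref{main2}.

For \eqref{main1}, apply Proposition \ref{ceil} with a parameter $\gamma'$ small compared with $\gamma/d$, and with $R'=R^{1-2\gamma'}$. If $R$ is large in terms of $d$ and $\gamma'$, then for all $L\ge2$,
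\[
C_0(R')^{1+\gamma'}\log(LR')\le C_0R^{1-\gamma'}\log(LR)\le R\log L,
\]
and \eqref{main1} follows. For bounded $R$ the origin suffices.
\end{proof}

\begin{remark}
Let $d$ be odd, and multiply \eqref{sparse} by $e^{-|j_d|}$. The result satisfies \eqref{ell}, and it exceeds $\exp(-CR^\alpha)$ on only $O(R^{(d-1)/2+\alpha})$ sites of $Q_R$. So in odd dimensions \eqref{main1} fails, for small $\gamma$, if $L^{-R}$ is replaced by $\exp(-CR^\alpha)$ with $\alpha<1$.
\end{remark}

For even $d$, Theorem \ref{thm3} is contained in \eqref{main2}, because $c$ does not depend on $L$. We now give an algebraic proof for all dimensions. It rests on Li's Pascal uncertainty principle \cite{Li2}, whose short proof we include. The logarithm of \cite{LSZ} is avoided by counting only the points on the boundary of each simplex.

Write $\#p$ for the number of monomials of a polynomial $p$, $\one_J=\sum_{k\in J}e_k$, and $\one=(1,\dots,1)$.

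\begin{lemma}\label{pascal}
If $p\in\C[s_1,\dots,s_m]$ contains the monomial $s^b$, then
\[
\sum_{J\subset\{1,\dots,m\}}\#p(\cdot+\one_J)\ge\prod_{k=1}^m(b_k+1).
\]
\end{lemma}

\begin{proof}
Let $m=1$ and $\ell=\deg p$. Normalize $p$ to be monic and take the real parts of its coefficients. This does not increase the left-hand side, so we may assume that $p$ is real. Let $z_l$ be the number of distinct zeros of $p^{(l)}$ in $[0,1]$, and $z_l'$ the number of them in $\{0,1\}$. Then $z_0\ge z_0'$, and Rolle's theorem gives $z_l\ge z_{l-1}-1+z_l'$. Since $z_\ell=0$, we get $\sum_{l=0}^\ell z_l'\le\ell$. That is, $\#p+\#p(\cdot+1)\ge\ell+2$.

For $m>1$, write $s=(s_1,s')$, and let $\tilde p(s')$ be the coefficient of $s_1^{b_1}$ in $p$. Take $J'\subset\{2,\dots,m\}$ and a monomial of $\tilde p(s'+\one_{J'})$. Its coefficient in $p(s_1,s'+\one_{J'})$ is a polynomial in $s_1$ of degree at least $b_1$. By the case $m=1$, it contributes at least $b_1+1$ to the terms $J=J'$ and $J=J'\cup\{1\}$ together. The induction hypothesis for $\tilde p$ completes the proof.
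\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $d=1$, the function $u$ cannot vanish at two consecutive sites of $Q_R$, and the result follows. Let $d\ge2$. We may assume $R\ge8d$, and we use $n$, $N$, $Y$, $a(j)$ and $O_y$ from Section 2. For a multi-index $a$, let $\Pi(a)$ be the product of the $d-2$ largest of the numbers $a_k+1$. Put $\ell=\lfloor d/2\rfloor-1$.

Fix $y\in Y$. Let $m\le N$ be the smallest value of $|a(j)|_1$ over the sites $j\in O_y$ with $u_j\ne0$, and choose an orthant in which it is attained. Consider the nonzero homogeneous polynomial
\[
F(w)=\sum_{|a|_1=m}u_{j(a)}\frac{w^a}{a!}.
\]
If $|a|_1=m-1$, then $u$ vanishes at $j(a)$ and at all its neighbors other than the $j(a+e_k)$. So the equation at $j(a)$ reads $\sum_ku_{j(a+e_k)}=0$. This means that $\sum_k\partial_kF=0$, that is, $F(w+t\one)=F(w)$ for all $t$.

Let $\nu$ be the number of monomials $w^b$ of $F$ with $\min_kb_k=0$. Among all the monomials of $F$, choose $w^a$ with $\Pi(a)$ largest. Permute the coordinates so that $a_1\ge\dots\ge a_d$, and put $p(s)=F(s,1,0)$ for $s\in\C^{d-2}$. By translation invariance, $p(s+\one)=F(s,0,-1)$. By homogeneity, both $p$ and $p(\cdot+\one)$ have at most $\nu$ monomials.

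Each $p(\cdot+\one_J)$ is obtained from one of these two polynomials by shifting at most $\ell$ variables. Hence it has at most $(N+1)^\ell\nu$ monomials. On the other hand, $F(w)=F(w_1-w_d,\dots,w_{d-1}-w_d,0)$ contains $w^a$. So $p$ contains a monomial whose exponents are at least $a_1,\dots,a_{d-2}$. Lemma \ref{pascal} gives
\[
2^{d-2}(N+1)^\ell\,\nu\ge\Pi(a),
\]
which also holds trivially when $d=2$. By the choice of $a$, it follows that
\begin{equation}\label{facet}
\sum_{\substack{j\in O_y,\ u_j\ne0\\ \min_ka_k(j)=0}}\frac1{\Pi(a(j))}\ge cN^{-\ell}.
\end{equation}

We sum \eqref{facet} over $y\in Y$. A fixed site $j$ contributes at most
\[
2^d\,d!\sum_{N\ge b_1\ge\dots\ge b_{d-1}\ge0}\frac1{(b_1+1)\cdots(b_{d-2}+1)}=2^d\,d!\,(N+1),
\]
as one sees by summing first in $b_{d-1}$, then in $b_{d-2}$, and so on. The number of sites of $Q_R$ with $u_j\ne0$ is therefore at least $cn^dN^{-\ell-1}\ge cR^{\lceil d/2\rceil}$.
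\end{proof}

\end{document}
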